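\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\def\<{\langle}
\def\>{\rangle}
\def\d{\,{\rm d}}
\def\div{{\rm div}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\M{\mathcal{M}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\T{\mathcal{T}}
\def\I{\mathcal{I}}
\def\Lg{\mathsf{L}}
\def\one{\mathbf{1}}
\def\p{\partial}
\def\eps{\varepsilon}
\def\vphi{\varphi}

\begin{document}

\title{Optimal uniform-in-time propagation of chaos for the Kac model of the Landau-Coulomb equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Kac's $N$-particle model for the space-homogeneous Landau-Coulomb equation, started from independent velocities whose law has finite Fisher information and finite moments of all orders. We prove that the $m$-particle marginal stays within $Cm/N$ of the tensorised Landau solution in $L^1$, and that the total relative entropy of the system is at most $C$. The constant is independent of $m$, $N$ and time. Both rates are optimal.
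\end{abstract}

\section{Introduction}

The Landau equation \cite{landau} models the relaxation of a plasma under Coulomb collisions. In three dimensions and without space dependence, the velocity distribution solves
\begin{equation}\label{landau}
\p_tf=\div(\bar A\nabla f-\bar Bf)=\bar A:\nabla^2f+8\pi f^2,\qquad f(0)=f^0,
\end{equation}
where $\bar A=A*f$, $\bar B=B*f$ and
$$
A(z)=\frac1{|z|}\Big({\rm Id}-\frac{z\otimes z}{|z|^2}\Big),\qquad B(z)=\div A(z)=-\frac{2z}{|z|^3}.
$$
Kac's programme \cite{kac} asks for a derivation of such equations from a random system of $N$ particles whose binary collisions conserve momentum and energy. For \eqref{landau}, the joint density of the velocities $(v^1,\dots,v^N)$ obeys the Liouville equation
\begin{equation}\label{liouville}
\p_tf_N=\frac1N\sum_{i<j}L_{ij}f_N,\qquad L_{ij}=\nabla_{ij}\cdot A(v^i-v^j)\nabla_{ij},\qquad f_N(0)=(f^0)^{\otimes N},
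\end{equation}
with $\nabla_{ij}=\nabla_{v^i}-\nabla_{v^j}$. As $N\to\infty$, the equations for the marginals $f_{N,m}$ formally become the Landau hierarchy $\p_tf_m=\sum_{i\le m}\int L_{i,m+1}f_{m+1}\d v^{m+1}$, of which $f^{\otimes m}$ is a solution. Propagation of chaos is the statement that $f_{N,m}$ converges to this particular solution. To connect the relaxation of the particles with that of \eqref{landau}, one wants the convergence to be uniform in time.

Uniform estimates were obtained by Mischler-Mouhot \cite{MM} for the Boltzmann equation, and by Carrapatoso \cite{carrapatoso}, Fournier-Guillin \cite{FG} and Feng-Liu-Wang \cite{FLW} for the Landau equation with Maxwellian molecules. In the Coulomb case, Miot-Pulvirenti-Saffirio \cite{MPS} derived the hierarchy from a regularised system. Carrillo-Guo \cite{CG} extended the monotonicity theorem of Guillen-Silvestre \cite{GS} for the Fisher information to \eqref{liouville}. They deduced that $f_{N,m}$ converges to a solution of the hierarchy along a subsequence. Feng-Wang \cite{FW1} identified the limit as $f^{\otimes m}$ under further assumptions, and Tabary \cite{tabary} proved a parallel result for a regularised system.

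The known rates for the Coulomb potential concern the total relative entropy
$$
H_N(t):=\int_{\R^{3N}}f_N(t)\log\frac{f_N(t)}{f(t)^{\otimes N}},
$$
which we do not divide by $N$. They follow the method of Jabin-Wang \cite{JW} and require
\begin{equation}\label{old}
0<f^0\le Ce^{-c|v|^2},\qquad|\nabla^k\log f^0|\le C\<v\>^k\quad(k=1,2).
\end{equation}
Feng-Wang \cite{FW2} proved $H_N(t)\le C\exp(Ct\sqrt{\log N})$ and $\sup_tH_N(t)\le CN\exp(-c(\log N)^{1/5})$. Du \cite{Du1} improved the first bound to $H_N\le C_T$ on $[0,T]$ and the exponent $1/5$ to $2/5$; see also \cite{Du2}. For the marginals, this gives the $L^1$ rate $C_T\sqrt{m/N}$ on bounded intervals, and a uniform rate slower than every power of $N$.

We prove that $H_N$ is bounded independently of both $N$ and $t$, and that the marginals converge at the rate $m/N$ uniformly in time. This is the order found by Lacker \cite{lacker} for mean-field diffusions with regular drift. We also remove the conditions \eqref{old}: the initial density may be unbounded or compactly supported.

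\subsection{Main results}

We write $\<v\>=(1+|v|^2)^{1/2}$, $I(\rho)=\int|\nabla\rho|^2/\rho$ for the Fisher information, and $\M$ for the standard Maxwellian. A collision invariant is a linear combination of $1,v_1,v_2,v_3,|v|^2$.

\begin{assumption}\label{ass}
The initial datum $f^0$ is a probability density on $\R^3$ such that
\begin{itemize}
\item[1.] $\int vf^0=0$ and $\int|v|^2f^0=3$;
\item[2.] $I(f^0)<\infty$;
\item[3.] $\int\<v\>^nf^0<\infty$ for every $n$.
\end{itemize}
\end{assumption}

The first two items amount to the hypotheses of \cite{CG}. We denote by $f_N$ the weak solution of \eqref{liouville} given by \cite[Proposition 2.1]{CG}, whose construction is recalled in Section \ref{sec liouville}. We denote by $f$ the unique finite-energy solution of \eqref{landau} in $L^1_{loc}([0,\infty);L^\infty)$; see Section \ref{sec landau}.

\begin{theorem}\label{main}
Under Assumption \ref{ass}, there is a constant $C$ depending only on $f^0$ such that, for all $N\ge2$ and $1\le m\le N$,
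\begin{equation}\label{main L1}
\sup_{t\ge0}\big\|f_{N,m}(t)-f(t)^{\otimes m}\big\|_{L^1(\R^{3m})}\le C\,\frac mN,
\end{equation}
and
\begin{equation}\label{main H}
\sup_{t\ge0}H_N(t)\le C.
\end{equation}
\end{theorem}

\begin{proposition}[Optimality]\label{optimal}
Under Assumption \ref{ass}, suppose that $\int\iota^2f(t)\ne\int\iota^2f^0$ for some $t>0$ and some collision invariant $\iota$. Then there is $c>0$ such that, for large $N$ and all $2\le m\le N$,
$$
\|f_{N,m}(t)-f(t)^{\otimes m}\|_{L^1}\ge c\,\frac mN,\qquad H_N(t)\ge c.
$$
This applies to every large $t$ if the covariance matrix of $f^0$ is not the identity.
\end{proposition}

\begin{remark}
Some moments beyond the energy are necessary. Suppose that $f^0$ satisfies items 1 and 2, that $f(t)\rightharpoonup\M$ as $t\to\infty$, and that \eqref{main H} holds. The law of $N^{-1/2}\sum_i(|v^i|^2-3)$ under $f_N(t)$ does not depend on $t$. By lower semicontinuity, it has bounded entropy relative to the corresponding law under $\M^{\otimes N}$. It is therefore tight in $N$, and the converse of the central limit theorem gives $\int|v|^4f^0<\infty$. We do not determine the least sufficient number of moments. Our argument also bypasses, and does not settle, the uniqueness question for the hierarchy raised in \cite{CG}.
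\end{remark}

The relative entropy method needs exponential moments of the error made by inserting $f^{\otimes N}$ into \eqref{liouville}. We follow instead an $L^{1+s}$ norm of the relative density, truncated at a large power of $N$. The exponent varies in time, a device borrowed from Gross \cite{gross}. Because of the truncation, only moments of order $\log N$ are needed. These are governed by the $L^2(f\otimes f)$ norm of $q=L_{12}(f\otimes f)/(f\otimes f)$, a norm which also underlies the duality method of \cite{BDJ,FW1}. It is integrable over all times, since $q$ vanishes at equilibrium, and so $s$ stays away from zero.

Section \ref{sec landau} collects estimates on $f$, and Section \ref{sec liouville} proves the truncated $L^{1+s}$ bound. Section \ref{sec first} treats the first marginal. The proofs of the main results are completed in Section \ref{sec end}. Unless stated otherwise, the constants $c,C>0$ depend only on $f^0$ and on auxiliary exponents, and never on $N$, $m$ or time.

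\section{Uniform estimates of the Landau equation}\label{sec landau}

Approximate $f^0$ in $L^1$ by smooth positive normalised densities with Gaussian tails, keeping the Fisher information and each moment bounded. For such data, \cite[Theorem 1.2]{GS} gives a global smooth positive solution in the Schwartz class with nonincreasing Fisher information. By \cite[Lemma 8 and Theorem 2]{CDH}, each moment grows at most linearly, and the entropy relative to $\M$ is at most $C_n\<t\>^{-n}$ for every $n$. The constants there depend on the initial entropy and finitely many initial moments. The Sobolev, Pinsker and Cauchy-Schwarz inequalities then give
\begin{equation}\label{basic}
I(f)+\|f\|_{L^3}\le C,\qquad\int\<v\>^n|f-\M|\le C_n\<t\>^{-n}\quad\text{for every }n.
\end{equation}
The constants in this section depend only on those in \eqref{basic}. In the limit, our estimates therefore yield a solution with datum $f^0$, smooth and positive for $t>0$, which satisfies all of them. By \eqref{upper} it lies in $L^1_{loc}([0,\infty);L^\infty)$, where finite-energy solutions are unique \cite{fournier}.

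We set
$$
\tau=\min(t,1),\qquad\Lg=1+|\log\tau|,\qquad u=\nabla\log f,\qquad\omega=\<v\>+|\log\tau|+|\log f|.
$$
For functions of two velocities $(v,w)$ we write $z=v-w$, $\phi_*=\phi(w)$, $P=\<v\>+\<w\>$ and $\Omega=\omega+\omega_*$. Lebesgue norms are denoted by $\|\cdot\|_{L^r}$, whereas $\|\cdot\|_r$ is the $L^r$ norm with respect to $f$ or a tensor power of $f$. We identify a density with the corresponding measure. Hardy's inequality, Young's convolution inequality and \eqref{basic} give
\begin{equation}\label{hardy}
\sup_v\int\frac{f_*}{|z|^2}\d w\le C,\qquad\big\||z|^{-1}\big\|_r\le C_r\quad(r<3),\qquad\|\omega\|_r\le C_r\Lg\quad(r<\infty).
\end{equation}
In particular $|\bar A|+|\nabla\bar A|\le C$.

\begin{proposition}[Pointwise estimates]\label{pointwise}
For all $t>0$ and $v,w\in\R^3$,
\begin{align}
|\nabla^kf|&\le C_{k,n}\,\tau^{-3/4-k/2}\<v\>^{-n}\qquad(k,n\ge0),\label{upper}\\
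|\nabla^kf|&\le C\tau^{-k/2}\omega^Cf\qquad(k\le3),\label{logder}\\
f(t,v)&\ge f(t-\tau/2,w)\exp\big(-CP^6(1+|z|^2/\tau)\big).\label{harnack}
\end{align}
In particular $|\log f|\le C\tau^{-1}\<v\>^8$.
\end{proposition}

We first prove a coercivity lemma, which will also be applied to empirical measures. It is in the spirit of \cite{desvillettes} and \cite[Proposition 5.8]{FW2}. For a vector field $X$ let
$$
D_X(v,w)=A(z):(X-X_*)^{\otimes2}=|z|^{-3}|z\times(X-X_*)|^2,\qquad D_X(v,v)=0.
$$
Let $\T$ be the set of triples $(w_1,w_2,w_3)$ with $|w_l|\le3$ and $|(w_2-w_1)\times(w_3-w_1)|\ge c_0$. Since $f(\{|v|\le3\})\ge2/3$ and $\|f\|_{L^3}\le C$, we can fix $c_0>0$ such that $f^{\otimes3}(\T)\ge1/4$ at all times.

\begin{lemma}\label{rigid}
Let $\mu$ be a probability measure with $\mu^{\otimes3}(\T)\ge1/8$, and let $X\in L^2(\mu;\R^3)$. Then there are $\alpha\in\R^3$ and $\lambda\in\R$ such that
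$$
\int\<v\>^{-3}|X-\alpha-\lambda v|^2\d\mu\le C\iint D_X\d\mu\d\mu,\qquad|\alpha|^2+\lambda^2\le C\int|X|^2\d\mu.
$$
\end{lemma}

\begin{proof}
Fix a triple in $\T$. Taking differences of the vectors $(v-w_l)\times\xi$ shows that
\begin{equation}\label{triangle}
\sum_l|(v-w_l)\times\xi|^2\ge c\,(|\xi|^2+|v\times\xi|^2).
\end{equation}
If $X(w_k)-X(w_l)$ is a multiple of $w_k-w_l$ for all three sides, then summing around the triangle shows that the three multiples agree. In that case $X=\alpha+\lambda v$ at the vertices. In general, let $\alpha+\lambda v$ be the least-squares fit of $X$ at the vertices, and let $X'=X-\alpha-\lambda v$. By compactness of $\T$,
$$
\sum_l|X'(w_l)|^2\le C\sum_{k<l}D_X(w_k,w_l),\qquad|\alpha|^2+\lambda^2\le C\sum_l|X(w_l)|^2.
$$
Since $D_{X'}=D_X$, inequality \eqref{triangle} with $\xi=X'(v)$ gives
$$
\int\<v\>^{-3}|X'|^2\d\mu\le C\sum_l\int D_X(v,w_l)\d\mu(v)+C\sum_{k<l}D_X(w_k,w_l).
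$$
By Markov's inequality, some triple in $\T$ makes each of the last two right-hand sides at most $20$ times its $\mu^{\otimes3}$-mean.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pointwise}]
Let $\sigma(v)$ be the positive symmetric matrix with $|\sigma(v)\xi|^2=\<v\>^{-3}(|\xi|^2+|v\times\xi|^2)$. It satisfies $\<v\>^{-3/2}\le\sigma\le1$, and $\sigma^2$ varies by a bounded factor on balls of bounded radius. We have $c\sigma^2\le\bar A\le C\sigma^2$. The lower bound follows from \eqref{triangle}. For the upper bound, use the energy where $|z|\ge\<v\>/2$, and \eqref{hardy} with the sixth moment elsewhere.

Around a point $(t_0,v_0)$ we use the coordinates
\begin{equation}\label{chart}
t=t_0+r^2s,\qquad v=v_0+r\sigma(v_0)x,\qquad r=\tfrac12\sqrt{\tau(t_0)}\,\<v_0\>^{-3},
\end{equation}
and write $Q_\rho=(-\rho^2,0]\times\{|x|<\rho\}$. In $Q_1$, the function $\hat f(s,x)=f(t,v)$ solves
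$$
\p_s\hat f=\div(a\nabla\hat f-\hat f\,\div a)=a:\nabla^2\hat f+a_0\hat f,\qquad a=\sigma(v_0)^{-1}\bar A\sigma(v_0)^{-1},\quad a_0=8\pi r^2f.
$$
Here $c\le a\le C$ and $|\nabla a|\le Cr\<v_0\>^3\le C$. We use the local boundedness and Harnack estimates \cite{AS}, and the interior Schauder estimates in $x$, which need no regularity in time \cite{lieberman}.

\emph{Proof of \eqref{upper}.} By \eqref{basic}, the $L^2$ norm of $f$ on the unit ball around $v_0$ is at most $C_n\<v_0\>^{-n}$. Local boundedness gives the case $k=0$. Assume \eqref{upper} up to order $k$. Split $A=A_1+A_2$ smoothly at $|z|\sim\sqrt\tau$, so that
$$
\|\nabla A_1\|_{L^1}\le C\sqrt\tau,\qquad\|\nabla A_1(\cdot+y)-\nabla A_1\|_{L^1}\le C\tau^{1/4}|y|^{1/2},\qquad|\nabla^{j+1}A_2|\le C_j\tau^{-j/2}|z|^{-2}.
$$
Then $\nabla^{k+1}\bar A=\nabla A_1*\nabla^kf+\nabla^{k+1}A_2*f$ is bounded by $C\tau^{-1/4-k/2}$, and its $C^{1/2}$ seminorm by $C\tau^{-1/2-k/2}$. So $a$ is bounded in $C_x^{k+1,1/2}$, and the Schauder estimate in divergence form gives \eqref{upper} at order $k+1$. In particular, all $x$-derivatives of $a$ and $a_0$ are bounded in $Q_1$.

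\emph{Proof of \eqref{harnack}.} Harnack's inequality gives
\begin{equation}\label{localharnack}
\hat f(s,x)\le C\hat f(0,0)\quad\text{if }|x|^2\le-s\le1/4.
\end{equation}
Cut the segment from $(t-\tau/2,w)$ to $(t,v)$ into $\lceil CP^6(1+|z|^2/\tau)\rceil$ equal pieces and apply \eqref{localharnack} to each. The bound on $|\log f|$ follows, because $f(t-\tau/2,w)\ge c$ for some $|w|\le3$.

\emph{Proof of \eqref{logder}.} We use the Bernstein argument of Souplet-Zhang \cite{SZ}; a global Bernstein argument under \eqref{old} appears in \cite{FW2}. Let $y=1+\log(\sup_{Q_1}\hat f/\hat f)\ge1$, $\ell=\log y$ and $Z=|\nabla\ell|^2$. Then
$$
\p_s\ell=a:\nabla^2\ell+(1-y)\,a\nabla\ell\cdot\nabla\ell-a_0/y.
$$
Differentiate, and absorb the term containing $\nabla a:\nabla^2\ell$ by ellipticity. This gives
$$
(\p_s-a:\nabla^2)Z\le y\,\big(-cZ^2+C+CZ^{1/2}|\nabla Z|\big).
$$
Let $\zeta$ be a cut-off equal to $1$ on $Q_{1/2}$ and vanishing near the parabolic boundary of $Q_1$. At a positive maximum of $\zeta^2Z$ we have $|\nabla Z|\le CZ/\zeta$, and hence
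$$
0\le\zeta^2y\,(-cZ^2+C+CZ^{3/2}/\zeta)+CZ.
$$
Multiplying by $\zeta^2/y$ shows that $\zeta^2Z\le C$. Thus $|\nabla\log y|\le C$ in $Q_{1/2}$.

Put $y_0=y(0,0)\le C\omega(t_0,v_0)$. By \eqref{localharnack}, $y(s,0)\ge y_0-C$ for $-1/4\le s\le0$. The gradient bound then gives $y\ge y_0-C$, that is $\hat f\le C\hat f(0,0)$, on $Q_{1/(2y_0)}$. The Schauder estimates on this cylinder give $|\nabla^k\hat f(0,0)|\le Cy_0^k\hat f(0,0)$, which implies \eqref{logder}.
\end{proof}

We now estimate the kernel
$$
q=\frac{L_{12}(ff_*)}{ff_*}=A(z):(\nabla u+\nabla u_*)+2B(z)\cdot(u-u_*)+D_u.
$$
It satisfies $\int qf_*\d w=\p_t\log f$ and $\iint qff_*=0$. Since $A(z)z=0$, integrating $L_{12}$ by parts on a set $\{|z|>\delta\}$ produces no boundary term. We use this repeatedly.

\begin{lemma}\label{kernel}
There is a function $\beta(t,v)\ge0$ such that
\begin{equation}\label{beta}
|q|\le\frac{\beta+\beta_*}{|z|},\qquad D_u\le\frac{\beta+\beta_*}{\max(|z|,\sqrt\tau)},\qquad\|\beta\|_r\le C_r\tau^{-1}\Lg^C\<t\>^{-2}\quad(r<\infty).
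\end{equation}
Moreover,
\begin{equation}\label{kappa}
\kappa:=\|q\|_2\le C\tau^{-5/6}\<t\>^{-2},\qquad\sup_v\int\frac{|\nabla^2f(w)|}{|z|}\d w\le C\tau^{-5/6}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{logder}, $|\nabla\omega|\le C\tau^{-1/2}\omega^C$. So $\omega\le2\omega(v)$ on the ball of radius $c\sqrt\tau\,\omega(v)^{-C}$ around $v$. Using the bound on $\nabla u$ if $w$ lies in this ball, and the bound on $u$ otherwise, we get
\begin{equation}\label{lip}
|u-u_*|\le C\Omega^C\min(\tau^{-1/2},\tau^{-1}|z|).
\end{equation}
On bounded time intervals we can therefore take $\beta=C\tau^{-1}\omega^C$.

For large $t$, let $\epsilon=\|f-\M\|_{W^{2,\infty}}+e^{-t}$ and let $E$ be the ball $\{\M\ge\epsilon^{1/4}\}$. By \eqref{basic}, \eqref{upper} and interpolation, $\epsilon$ and $f(E^c)$ decay faster than any power of $t$. On $E$ we have $|u+v|+|\nabla(u+v)|\le C\sqrt\epsilon$, and neither $q$ nor $D_u$ changes when $u$ is replaced by $u+v$. If $v\in E$ and $w\notin E$, then $\omega\le C\<v\>^2\le C\omega_*^2$. So $\beta=C\sqrt\epsilon+C\omega^C\one_{E^c}$ satisfies \eqref{beta}.

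For $t\ge1$, the bound on $\kappa$ follows from \eqref{beta} and \eqref{hardy}. Let $t\le1$. Where $|z|\le\sqrt\tau$, we have $q^2\le C\tau^{-8/5}\Omega^C|z|^{-14/5}$, whose mean is at most $C\tau^{-8/5}\Lg^C$. Elsewhere $|\nabla_{12}q|\le C\tau^{-3/2}\Omega^C/|z|$. Since $\|(u-u_*)/|z|\|_2\le C\|u\|_2\le C$, we obtain
$$
\iint_{|z|>\sqrt\tau}q^2ff_*=-\iint_{|z|>\sqrt\tau}\nabla_{12}q\cdot A(z)(u-u_*)ff_*\le C\tau^{-3/2}\Lg^C.
$$
This proves the first part of \eqref{kappa}. Similarly,
$$
\int\frac{|\nabla^2f|^2}f=-\int\nabla f\cdot\div\Big(\frac{\nabla^2f}f\Big)\le C\tau^{-3/2}\Lg^C,
$$
and the second part follows from Cauchy-Schwarz and \eqref{hardy}.
\end{proof}

Because $f^0$ is rough, we will compare $f_N$ with the Landau solution at a slightly later time. The next lemma controls the cost of this shift.

\begin{lemma}\label{shift}
Let $s_0=1/100$. For all $t,t'\ge0$, and for $0<t\le1$ in the second inequality,
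$$
\big\|\sqrt{f(t)}-\sqrt{f(t')}\big\|_{L^2}^2\le C|t-t'|^{2/3},\qquad\int_{\<v\>\le t^{-1/6}}f^0\Big(\frac{f^0}{f(t)}\Big)^{s_0}\le1+Ct^{3/5}.
$$
\end{lemma}

\begin{proof}
Let $\zeta_r$ be a mollifier at scale $r$. The flux in \eqref{landau} is bounded in $L^1$, so $\|(f(t)-f(t'))*\zeta_r\|_{L^1}\le C|t-t'|/r$. By convexity of the squared Hellinger distance, $\|\sqrt f-\sqrt{f*\zeta_r}\|_{L^2}^2\le Cr^2I(f)$. The choice $r=|t-t'|^{1/3}$ gives the first bound.

Let $E=\{\<v\>\le t^{-1/6}\}$ and $v_0\in E$. In the coordinates $(ts,v_0+\sqrt t\,\sigma(v_0)x)$, with $0<s\le1$ and $|x|<3$, the matrix $a$ is again uniformly elliptic and Lipschitz in $x$. The function $\zeta=(4-|x|^2)_+^3$ satisfies $a:\nabla^2\zeta+2\,\div a\cdot\nabla\zeta\ge-C\zeta$. Hence $\int\zeta f(t/2)\ge c\int\zeta f^0$, and Harnack's inequality gives
$$
f(t,v_0)\ge c\int_{|v-v_0|\le t}f^0.
$$
Put $\rho=f^0/f(t)$. Covering $E$ by $Ct^{-4}$ cubes of diameter $t$, we find $\int_E\rho\le Ct^{-4}$. By Cauchy-Schwarz, $\int_Ef^0\rho^{1/2}\le Ct^{-2}$. The first bound gives $f^0(\{\rho>4\})\le Ct^{2/3}$, so by H\"older's inequality
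$$
\int_{E\cap\{\rho>4\}}f^0\rho^{s_0}\le Ct^{\frac23(1-2s_0)-4s_0}\le Ct^{3/5}.
$$
For the remaining part, integrate $\rho\min(\rho,4)^{s_0}\le1+(1+s_0)(\rho-1)+C(\sqrt\rho-1)^2$ against $f(t)$.
\end{proof}

\section{Uniform estimates of the Liouville equation}\label{sec liouville}

We abbreviate $F=f_N$ and $F_m=f_{N,m}$. Following \cite[Section 2]{CG}, $F(t)$ is for every $t$ the $L^1$ limit, along a sequence $\eps\to0$, of smooth positive rapidly decaying solutions $F^\eps$ of a regularised equation. In that equation $A(z)$ is replaced by $\chi(|z|/\eps)A(z)$ and the term $\eps\Delta F^\eps$ is added. The data are tensor powers of approximations of $f^0$ as in Section \ref{sec landau}. We take $\chi(r)=r^3$ near $0$, $\chi=1$ on $[2,\infty)$ and $0\le r\chi'\le3\chi$. Then the coefficients are smooth, and the Fisher information is nonincreasing by \cite[Lemmas 2.2 and 2.3]{CG}. Our proofs apply to any such limit.

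The $L^2$ norm of $F^\eps$ is also nonincreasing, and the law of the total momentum and energy under $F$ is constant in time. With Hardy's inequality we thus have, uniformly in time,
\begin{equation}\label{Fbounds}
I(F_m)\le Cm,\qquad\iint\frac{F_2}{|z|^2}\le C,\qquad\int F^2\le C^N,\qquad\int\<v\>^nF_1\le C_nN^n.
\end{equation}

From now on we set
$$
t_N=N^{-7/4},\qquad g(t)=f(t+t_N),\qquad G=g^{\otimes N},\qquad h=F/G.
$$
\emph{The quantities $\tau,\Lg,\bar A,\bar B,u,\omega,q,\beta,\kappa$ and the norms $\|\cdot\|_r$ now refer to the time $t+t_N$}, and $\E$ denotes expectation under $G$. Thus $\tau\ge t_N$, $\Lg\le C\log N$, and by Lemma \ref{shift}
\begin{equation}\label{hell}
\|\sqrt f-\sqrt g\|_{L^2}^2\le CN^{-7/6}.
\end{equation}
We also write $\Gamma(\phi)=\frac1N\sum_{i<j}A(v^i-v^j):(\nabla_{ij}\phi)^{\otimes2}$. The central estimate of the paper is the following.

\begin{proposition}[Truncated $L^{1+\theta}$ bound]\label{renyi}
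There is $\theta\in(0,s_0]$, depending only on $f^0$, with the following property. For every $M\ge1$ and $N\ge2$, the function $\tilde h=\min(h,N^M)$ satisfies
$$
\sup_{t\ge0}\int F\,\tilde h^\theta+\int_0^\infty\D(t)\d t\le C_M,\qquad\text{where}\quad\D:=\E\,\frac{\Gamma(\tilde h)}{1+\tilde h}.
$$
\end{proposition}

It is essential that $\theta$ does not depend on $M$. The proof uses a moment inequality for $U$-statistics. For a kernel $K(v,w)$ put
$$
U[K]=\frac1N\sum_{i\ne j}K(v^i,v^j),\qquad K^\circ=K-\int Kg_*\d w-\int Kg\d v+\E K.
$$
We call $K$ canonical if $K=K^\circ$. If $K$ is symmetric and $\bar K=\int Kg_*\d w$, then
\begin{equation}\label{hoeffding}
\frac12U[K]=\frac12U[K^\circ]+\frac{N-1}N\sum_i\bar K(v^i)-\frac{N-1}2\,\E K.
\end{equation}
Let $\|K\|_{r,2}$ be the sum of the mixed norms of $K$ in $L^r_vL^2_w$ and $L^r_wL^2_v$, taken with respect to $g$.

\begin{lemma}[Gin\'e-Lata\l a-Zinn \cite{GLZ}]\label{GLZ}
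For $N$ independent identically distributed variables in any measurable space and $r\ge2$, we have, with an absolute constant $C$,
$$
\|U[K^\circ]\|_r\le C\Big(r\|K\|_2+r^{3/2}N^{\frac1r-\frac12}\|K\|_{r,2}+r^2N^{\frac2r-1}\|K\|_r\Big).
$$
\end{lemma}

This form results from decoupling \cite[Theorem 3.1.1]{PG} and from applying, in each of the two variables, Rosenthal's inequality for independent centred variables in a Hilbert space \cite{pinelis}:
$$
\Big\|\sum X_i\Big\|_r\le C\sqrt r\Big(\sum\|X_i\|_2^2\Big)^{1/2}+Cr\Big(\sum\|X_i\|_r^r\Big)^{1/r}.
$$

The kernel $q$ is too singular to have high moments. Close pairs will be absorbed by the dissipation, as in \cite[Lemma 2.5]{Du1}. This leads us to define
$$
\delta=\sqrt{t_N}=N^{-7/8},\qquad q_\delta=q\one_{|z|>\delta}+D_u\one_{|z|\le\delta},\qquad W=\frac12U[q_\delta]-\sum_i\bar q(v^i).
$$

\begin{lemma}\label{defect}
Let $\gamma=C_*(\kappa+N^{-1/20}\tau^{-1}\<t\>^{-2})$, where $C_*$ is large and depends only on $f^0$. For every $M\ge1$ and every function $0\le Y\le N^{2M}$ on $\R^{3N}$,
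$$
\E[WY]\le2\gamma\,\E[Y\log Y]+C\gamma+C_M\<t\>^{-2}.
$$
\end{lemma}

\begin{proof}
By \eqref{beta}, $\E|W|\le CN^3\<t\>^{-2}$. So we may assume that $N$ is large in terms of $M$. Let $\beta_0=N^{1/100}\tau^{-1}\<t\>^{-2}$. Let $K$ and $K'$ be $q_\delta$ and $q$ multiplied by the indicator of $\{\max(\beta,\beta_*)\le\beta_0\}$. By \eqref{beta}, the complement of this set has probability at most $C_nN^{-n}$ for every $n$. Therefore
$$
\|K-q_\delta\|_1+\|K'-q\|_1\le C_nN^{-n}\<t\>^{-2}.
$$
As $Y\le N^{2M}$, we may replace $W$ by
$$
W'=\frac12U[K]-\sum_i\bar K'(v^i)=\frac12U[K^\circ]+\sum_i\phi(v^i)-\frac{N-1}2\E K,\qquad\phi=\frac{N-1}N\bar K-\bar K'.
$$
Since $\delta\le\sqrt\tau$, we have $|K|\le2\beta_0/\max(|z|,\delta)$ and $|K-K'|\le4\beta_0|z|^{-1}\one_{|z|\le\delta}$. From \eqref{hardy} and $\E q=0$ we get
$$
\|K\|_2\le\kappa+C\beta_0\delta^{1/4},\qquad\|K\|_{r,2}\le C\beta_0,\qquad|\phi|\le C\beta_0\delta,\qquad|\E K|+|\E\phi|\le C\beta_0\delta^{3/2}.
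$$
Lemma \ref{GLZ} and Rosenthal's inequality now give
$$
\|W'\|_r\le Cr\kappa+Cr^2N^{-1/16}\beta_0
$$
for $r\ge32$, and hence for all $r\ge2$. If $C_*$ is large, then $\|W'\|_r\le e^{-2}r\gamma$ for $2\le r\le N^{1/400}$. In this range,
$$
\E(W'-r\gamma)_+\le\frac{\|W'\|_r^r}{(r\gamma)^{r-1}}\le re^{-2r}\gamma.
$$
Partition $\R^{3N}$ into the sets $\{r-2\le\log_+Y<r-1\}$, where $r$ is an integer and $2\le r\le2M\log N+2\le N^{1/400}$. On such a set,
$$
W'Y\le\gamma(2+\log_+Y)Y+e^r(W'-r\gamma)_+.
$$
Integrate, sum over $r$, and use $(2+\log_+Y)Y\le2Y\log Y+C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{renyi}]
By \eqref{kappa}, $\int_0^\infty\gamma\le C+CN^{-1/20}\log N\le C$. Define $s(t)$ by
$$
s'=-2\gamma s(1+s),\qquad s(0)=s_0.
$$
Then $s(t)\ge\theta$ for some $\theta>0$ independent of $t$, $N$ and $M$.

Let $\Lambda=N^M$. Let $\Phi_s$ be the $C^1$ convex function equal to $x^{1+s}$ on $[0,\Lambda]$ and affine on $[\Lambda,\infty)$. With $Y=\tilde h^{1+s}$, it satisfies
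$$
h\Phi_s'(h)-\Phi_s(h)=sY,\qquad h^2\Phi_s''(h)\le2sY,\qquad\p_s\Phi_s(h)\ge\frac{Y\log Y}{1+s},\qquad\Phi_s(h)\ge h\tilde h^s.
$$
We compute with $F^\eps$ in place of $F$, for $2\eps<\delta$. Write $A^\eps_{ij}$ for the regularised matrices and $\Gamma^\eps$ for the corresponding form. The integrations by parts are justified because $\Phi_s'$ is bounded and $\nabla\log G$ grows polynomially. We have
$$
\frac{\d}{\d t}\E\Phi_s(h)=\int\Phi_s'(h)\,\p_tF^\eps-s\,\E\Big[Y\sum_i\bar q(v^i)\Big]+s'\,\E\,\p_s\Phi_s(h).
$$
The pair $(i,j)$ contributes to the first term $1/N$ times
$$
-\E\big[\Phi_s''(h)A^\eps_{ij}:(\nabla_{ij}h)^{\otimes2}\big]-\E\big[h\Phi_s''(h)\nabla_{ij}h\cdot A^\eps_{ij}\nabla_{ij}\log G\big].
$$
Split the second expectation at $|v^i-v^j|=\delta$. In the far region we use $h\Phi_s''(h)\nabla h=s\nabla Y$ and integrate by parts, which gives $s\E[Yq\one_{|z|>\delta}]$. By Young's inequality, the near region contributes at most
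$$
\tfrac12\E\big[\Phi_s''(h)A^\eps_{ij}:(\nabla_{ij}h)^{\otimes2}\big]+s\,\E[YD_u\one_{|z|\le\delta}].
$$
In the same way, $\eps\Delta F^\eps$ contributes at most $\eps\Lambda^2NI(g)$. Hence
$$
\frac{\d}{\d t}\E\Phi_s(h)+\frac12\E[\Phi_s''(h)\Gamma^\eps(h)]\le s\big(\E[WY]-2\gamma\E[Y\log Y]\big)+C\eps\Lambda^2N.
$$
By Lemma \ref{defect}, the bracket is at most $C\gamma+C_M\<t\>^{-2}$. Moreover $\Phi_s''(h)\Gamma^\eps(h)\ge4\theta\,\Gamma^\eps\big((1+\tilde h)^{1/2}\big)$.

Integrate over $[0,t]$ and let $\eps\to0$. The function $\Phi_s$ is Lipschitz, and the dissipation is lower semicontinuous, since $(1+\tilde h)^{1/2}$ converges weakly in $H^1_{loc}$. Thus
$$
\E\Phi_{s(t)}(h(t))+\frac\theta2\int_0^t\D\le\E\Phi_{s_0}(h(0))+C_M.
$$
Finally, $\Phi_{s_0}(x)\le\min(x^{1+s_0},2\Lambda x)$. Lemma \ref{shift} gives
$$
\E\Phi_{s_0}(h(0))\le\big(1+CN^{-21/20}\big)^N+2\Lambda N\int_{\<v\>>t_N^{-1/6}}f^0\le C_M.
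$$
Since $\tilde h^\theta\le1+\tilde h^s$, the proposition follows.
\end{proof}

We record the consequences that will be used. Fix
$$
p=2+2/\theta,\qquad\eta=\frac1{20p},\qquad\delta'=N^{-1-7\eta}.
$$
Proposition \ref{renyi} gives $\|\tilde h\|_{1+\theta}\le C_M$ and $F(\{h>N^M\})\le C_MN^{-\theta M}$. Given $n\ge1$, take $M=3n/\theta$. By H\"older's inequality, for every function $Z$ on $\R^{3N}$,
\begin{equation}\label{transfer0}
\E[(1+\tilde h)Z^2]\le C_n\|Z\|_p^2,\qquad\Big|\int ZF-\E[\tilde hZ]\Big|\le C_nN^{-n}\|Z\|_{L^{3/2}(F)}.
\end{equation}
In particular,
\begin{equation}\label{transfer}
\int|Z|F\le C_n\|Z\|_p+C_nN^{-n}\|Z\|_{L^{3/2}(F)}.
\end{equation}
The last term is negligible whenever $Z$ is bounded by a polynomial in $N$ and the velocities. For instance, \eqref{Fbounds} improves to $\int\<v\>^nF_1\le C_n$ for all $n$.

\begin{lemma}\label{singular}
Fix $n\ge0$. If $\rho$ is one of the densities $F_2$, $F_1\otimes g$, $g\otimes g$, then
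\begin{equation}\label{near}
\iint_{|z|\le\delta'}P^n|z|^{-1}\rho\le CN^{-1-5\eta}.
\end{equation}
If $|K|\le R\,\Omega^n(1+|z|^{-1}\one_{|z|>\delta'})$ for a constant $R$, then
\begin{equation}\label{far}
\|U[K^\circ]\|_p\le C\|K\|_2+CRN^{-10\eta}.
\end{equation}
\end{lemma}

\begin{proof}
The integral in \eqref{near} is at most $(\delta')^{1-\eta}\iint P^n|z|^{\eta-2}\rho\le C(\delta')^{1-\eta}$, by the inequalities of H\"older and Hardy. For $|z|>\delta'$ we have $|z|^{-2}\le(\delta')^{-1/4}|z|^{-7/4}$ and $|z|^{-p}\le(\delta')^{2.9-p}|z|^{-2.9}$. So \eqref{hardy} gives
$$
\|K\|_{p,2}\le CRN^{1/4},\qquad\|K\|_p\le CR\,\Lg^CN^{1+7\eta-2.9/p}.
$$
Now \eqref{far} follows from Lemma \ref{GLZ}.
\end{proof}

\section{Convergence of the first marginal}\label{sec first}

\begin{proposition}\label{first}
For all $T\ge0$, we have $\|F_1(T)-f(T)\|_{L^1}\le C\min(N^{-1},T^{1/4})$.
\end{proposition}

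We test against the backward linearised equation, as is customary for weak error estimates; compare \cite{MM,DT}. Fix $T>0$ and $\vphi_T\in C_c^\infty(\R^3)$ with $|\vphi_T|\le1$. For a function $\vphi(t,v)$ define
$$
J=A(z)(\nabla\vphi-\nabla\vphi_*),\qquad K=\nabla_{12}\cdot J=L_{12}(\vphi+\vphi_*).
$$
These do not change if a collision invariant is added to $\vphi$. Integration by parts gives $\bar K=\A\vphi+\B\vphi$, where
$$
\A\vphi=\bar A:\nabla^2\vphi+2\bar B\cdot\nabla\vphi,\qquad\B\vphi=8\pi g\vphi+\Sigma,\qquad\Sigma(v)=\int A(z):\nabla^2g(w)\,\vphi(w)\d w.
$$
Let $\vphi$ solve
\begin{equation}\label{dual}
\p_t\vphi+\bar K=0\quad\text{on }[0,T],\qquad\vphi(T)=\vphi_T.
\end{equation}
The diffusion operator $\A$ has coefficients in $C_b^\infty$, and $\B$ is bounded on each $C_b^k$. So there is a unique solution with bounded derivatives. We need bounds on it that are independent of $N$, $T$ and $\vphi_T$. Put
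$$
\varrho=\min(\tau,T-t),\qquad\I_l=[T-l-1,T-l]\cap[0,T]\quad(l=0,1,\dots,\lfloor T\rfloor).
$$

\begin{lemma}\label{lemma dual}
For $k\le2$,
\begin{equation}\label{dual point}
|\nabla^k\vphi|\le C\<T-t\>^3\varrho^{-k/2}\<v\>^{Ck}.
\end{equation}
For each $l$ there is a collision invariant $\iota_l$, with coefficients bounded by $C$, such that $\psi=\vphi-\iota_l$ satisfies, for every $n$,
\begin{equation}\label{dual decay}
\sup_{\I_l}\big(\|\psi\|_2+\varrho^{1/2}\|\nabla\psi\|_6\big)+\int_{\I_l}\|\<v\>^{3/2}\nabla\psi\|_2^2\d t\le C_n\<l\>^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: energy estimate.} Let $\psi=\vphi-\iota$ for a fixed collision invariant $\iota$, and let $\Psi=\psi+\psi_*$. We have $\p_tg=\bar qg$ and $2\Psi L_{12}\Psi=L_{12}\Psi^2-2D_{\nabla\vphi}$. Consequently
\begin{equation}\label{energy}
\frac{\d}{\d t}\|\psi\|_2^2=\E[\bar q\psi^2]-\E[\Psi L_{12}\Psi]=\E D_{\nabla\vphi}-\E[q\psi\psi_*]\ge\E D_{\nabla\vphi}-\kappa\|\psi\|_2^2.
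\end{equation}
As $\kappa$ is integrable, $\|\psi(t)\|_2\le C\|\psi(t')\|_2$ for $t\le t'$. In particular $\|\vphi\|_2\le C$.

\emph{Step 2: pointwise bounds.} Let $\mathsf m(t)=\sup_{[t,T]}\|\vphi\|_{L^\infty}$. By \eqref{upper} and \eqref{kappa},
$$
|\Sigma|+|\B\vphi|\le C\tau^{-5/6}\mathsf m,\qquad|\nabla\Sigma|\le C\tau^{-4/3}\mathsf m,
$$
where for the second bound we split the integral at $|z|=\sqrt\tau$. Use the coordinates \eqref{chart}, with time reversed and $\varrho$ in place of $\tau$. There the source $r^2\Sigma$ has Lipschitz norm at most $C\mathsf m$. The Schauder estimates give $|\nabla^k\vphi|\le C\mathsf m\,\varrho^{-k/2}\<v\>^{Ck}$ for $k\le2$.

By the maximum principle, $\mathsf m(t)\le\mathsf m(t')+\int_t^{t'}\|\B\vphi\|_{L^\infty}$ for $t\le t'$. So $\mathsf m$ changes by a bounded factor on intervals of length one. For $1\le t\le T-1$, the function $|\nabla^2g|^2/g$ is bounded in $L^1\cap L^\infty$, whence $|\Sigma|\le C\|\vphi\|_2\le C$. For the same times,
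$$
\|g\vphi\|_{L^\infty}\le C\|g\vphi\|_{L^2}^{2/5}\|\nabla(g\vphi)\|_{L^\infty}^{3/5}\le C\mathsf m^{3/5}.
$$
Thus $\mathsf m(t)\le C+C(T-t)\mathsf m(t)^{3/5}$, which proves \eqref{dual point}.

\emph{Step 3: decay.} Let $d(t)$ be the distance in $L^2(g)$ from $\vphi$ to the collision invariants. By \eqref{basic}, their Gram matrix and its inverse are bounded uniformly in time. The minimiser is therefore differentiable in $t$ and has bounded coefficients, and \eqref{energy} gives $(d^2)'\ge\E D_{\nabla\vphi}-\kappa d^2$.

Fix $n$, let $\vartheta\le T/2$ be large in terms of $n$, and let $t\in[T-\vartheta,T]$. Since $t\ge\vartheta$, we have $\M/2\le g\le2\M$ on the ball $E=\{|v|^2\le n\log\vartheta\}$. The Gaussian Poincar\'e inequality holds on every ball with constant one. Together with Lemma \ref{rigid} for $\mu=g$ and $X=\nabla\vphi$, it gives
$$
\min_\iota\int_E|\vphi-\iota|^2\M\le C(n\log\vartheta)^{3/2}\,\E D_{\nabla\vphi}.
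$$
This minimiser also has bounded coefficients. By \eqref{dual point} and \eqref{basic}, it satisfies $\int_{E^c}|\vphi-\iota|^2g\le C_n\vartheta^{6-n/3}$. Hence
$$
d^2\le C_n\sqrt\vartheta\,\E D_{\nabla\vphi}+C_n\vartheta^{6-n/3}\quad\text{on }[T-\vartheta,T].
$$
Gronwall's lemma yields $d(T-\vartheta)^2\le Ce^{-c_n\sqrt\vartheta}+C_n\vartheta^{6-n/3}$. For $t\le T/2$ we use $d(t)\le Cd(T/2)$. It follows that $d(t)\le C_n\<T-t\>^{-n}$ for all $t$ and $n$. Taking for $\iota_l$ the minimiser at time $T-l$, we obtain the bound on $\|\psi\|_2$. The same decay holds with any polynomial weight, because $\|\<v\>^k\psi\|_2^2\le\|\psi\|_2\|\<v\>^{2k}\psi\|_2\le C_k\<l\>^3\|\psi\|_2$.

\emph{Step 4: gradients.} By \eqref{dual point} and $\|u\|_2\le C$,
$$
\|\nabla\psi\|_6^6=-\int\psi\,\div(g|\nabla\psi|^4\nabla\psi)\le C\<l\>^{15}\varrho^{-3}\|\<v\>^C\psi\|_2.
$$
Next let $\varpi=\<v\>^6$. Since $\p_tg=\A^*g$,
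$$
\frac{\d}{\d t}\int\varpi\psi^2g=\int\big(2\varpi\bar A\nabla\psi\cdot\nabla\psi+4\psi\bar A\nabla\psi\cdot\nabla\varpi+\psi^2\A\varpi-2\varpi\psi\B\psi\big)g.
$$
Here $\B\psi=\B\vphi+\A\iota_l$, so the last three terms contribute at most $C\<l\>^3\varrho^{-5/6}\|\psi\|_2$ in absolute value. Integrating over $\I_l$ and using $\bar A\ge c\<v\>^{-3}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{first}]
Let $\Theta(t)=\int\vphi(F_1-f)$. We must bound $\Theta(T)$, and we know that $\Theta(0)=0$. The weak forms of \eqref{landau} and \eqref{liouville}, together with \eqref{dual}, give
\begin{equation}\label{Theta}
\Theta'=\iint K\Big(\frac{N-1}{2N}F_2-F_1\otimes g-\frac12f\otimes f+f\otimes g\Big).
\end{equation}

\emph{Step 1: the ends of the time interval.} Each of the four densities in \eqref{Theta} has bounded Fisher information and moments. For $T-t\le1$, \eqref{dual point} gives $|J|^2\le C\varrho^{-3/2}P^C/|z|$. Writing $K=\nabla_{12}\cdot J$ and integrating by parts, we get $|\Theta'|\le C\varrho^{-3/4}$. This proves the bound $CT^{1/4}$. It also shows that the times $t\ge T-N^{-4}$ contribute at most $C/N$.

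Let $l_*=\lceil N^\eta\rceil$ and $T_*=(T-l_*)_+$. We claim that $|\Theta(T_*)|\le C/N$. If $T_*>0$, we may replace $\vphi$ by $\psi=\vphi-\iota_{l_*}$, since $F_1$ and $f$ have the same mass, momentum and energy. We have $\|\psi\|_2\le C_nN^{-n}$ for all $n$, and $|\psi|\le CN^{3\eta}\<v\>^2$. Interpolation and \eqref{transfer} give $\int|\psi|F_1\le C/N$. Also, by \eqref{hell} and H\"older's inequality,
$$
\int|\psi|f\le2\int|\psi|g+CN^{3\eta}\int\<v\>^2(\sqrt f-\sqrt g)^2\le\frac CN.
$$
This proves the claim. It remains to bound the integral of $N|\Theta'|$ over $[T_*,T-N^{-4}]$.

\emph{Step 2: reduction to a canonical kernel.} Let $t\in\I_l$ with $l<l_*$, and let $\psi=\vphi-\iota_l$. By \eqref{dual point},
\begin{equation}\label{KJ}
|K|\le CN^{3\eta}\varrho^{-1}P^C/|z|,\qquad|J|\le CN^{3\eta}\varrho^{-1/2}P^C/|z|.
\end{equation}
Using \eqref{hoeffding}, we rewrite \eqref{Theta} as
$$
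N\Theta'=\int SF-\frac N2\iint K\,(f-g)^{\otimes2},\qquad S=\frac12U[K^\circ]-\frac1N\sum_i\bar K(v^i)+\frac12\E K.
$$
Call a term \emph{small} if it is bounded by $CN^{-2\eta}\varrho^{-1}$. The double integral term is small, by Cauchy-Schwarz and \eqref{hell}. By \eqref{near}, the contribution of $K\one_{|z|\le\delta'}$ to $\int SF$ is small. We therefore multiply $K$ and $J$ by $\one_{|z|>\delta'}$ and keep the same notation. Since $J\cdot z=0$, this creates no singular part in $\div_vJ$, and $K=\nabla_{12}\cdot J$ still holds. By \eqref{transfer0}, we can replace $\int SF$ by $\E[\tilde hS]$ up to a small term. By Rosenthal's inequality, $\|\frac1N\sum_i\bar K(v^i)-\E K\|_p$ is small as well. We are left with
$$
\tfrac12\E\big[\tilde h\,U[K^\circ]\big]-\tfrac12\E K.
$$
A direct use of \eqref{far} would lose a logarithm, because $\varrho^{-1}$ is not integrable. We avoid this loss by moving one derivative onto $\tilde h$.

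\emph{Step 3: extracting a divergence.} Write $\div_gX=\div_vX+u\cdot X$ and $b=(u-u_*)\cdot J$. Since $J$ is antisymmetric,
$$
K(v,w)=(\div_gJ)(v,w)+(\div_gJ)(w,v)-b,\qquad\E K=-\E b.
$$
Let $J'=J-\int Jg_*\d w$, and decompose
$$
J'=y+\alpha(w)+\lambda(w)v,\qquad\alpha=\int J'g\d v,\quad\lambda=\frac13\int v\cdot J'g\d v.
$$
As $g$ has mean zero and second moment three, the kernels $y$ and $v\cdot y$ are canonical. With $b'=u\cdot\alpha(w)+(3+u\cdot v)\lambda(w)$, we get
\begin{equation}\label{split}
\tfrac12U[K^\circ]=U[\div_gy]+U[(b'-b/2)^\circ].
\end{equation}
The norm $\|(u-u_*)/|z|\|_r$ is at most $C$ for $r=2$, and at most $C\tau^{-1}\Lg^C$ for $r=18$ by \eqref{lip}. So it is at most $C\tau^{-2/5}$ for $r=3$. Likewise $\|\<v\>u\|_2^2\le\|u\|_2\|\<v\>^2u\|_2\le C\tau^{-4/5}$. Since $|J|\le(|\nabla\psi|+|\nabla\psi_*|)/|z|$, we obtain from \eqref{hardy} and \eqref{dual decay}
$$
\|b\|_2+\|b'\|_2\le C\tau^{-2/5}\|\nabla\psi\|_6\le C\<l\>^{-2}\varrho^{-9/10}.
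$$
By \eqref{KJ} and \eqref{logder}, estimate \eqref{far} applies to $b$ and $b'$ with $R=CN^{3\eta}\varrho^{-1}$. Thus $\E K$ and the last term of \eqref{split} contribute at most $C\<l\>^{-2}\varrho^{-9/10}$, plus a small term.

\emph{Step 4: use of the dissipation.} Put $Y_i=\frac1N\sum_{j\ne i}y(v^i,v^j)$. Integration by parts gives
$$
\E\big[\tilde h\,U[\div_gy]\big]=-\E\sum_i\nabla_{v^i}\tilde h\cdot Y_i.
$$
Define $\mathcal Y\ge0$ by
$$
\mathcal Y^2=\sum_i\<v^i\>^3|Y_i|^2+\Big|\sum_iY_i\Big|^2+\Big|\sum_iv^i\cdot Y_i\Big|^2.
$$
The last two sums are $U[y]$ and $U[v\cdot y]$. If $\epsilon_i$ are independent random signs, the square root of the first sum has $L^p$ norm at most $\|\sum_i\epsilon_i\<v^i\>^{3/2}Y_i\|_p$. This is a canonical $U$-statistic in the variables $(v^i,\epsilon_i)$, to which the proof of \eqref{far} applies unchanged. We also have $\|\<v\>^{3/2}y\|_2\le C\|\<v\>^{3/2}J\|_2\le C\|\<v\>^{3/2}\nabla\psi\|_2$. Therefore
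\begin{equation}\label{Y}
\|\mathcal Y\|_p\le C\|\<v\>^{3/2}\nabla\psi\|_2+CN^{-2\eta}\varrho^{-1/2}.
\end{equation}
Let $\mu=\frac1N\sum_i\delta_{v^i}$. By the bounded differences inequality, the event $E=\{\mu^{\otimes3}(\T)<1/8\}$ has $G(E)\le Ce^{-cN}$. Outside $E$ we apply Lemma \ref{rigid} with $X(v^i)=\nabla_{v^i}\tilde h$, and on $E$ we use Cauchy-Schwarz. This gives, almost everywhere,
$$
\Big|\sum_i\nabla_{v^i}\tilde h\cdot Y_i\Big|\le C\Big(\Gamma(\tilde h)+\frac{|\nabla\tilde h|^2}N\Big)^{1/2}\big(1+\sqrt N\one_E\big)\mathcal Y.
$$
By \eqref{Fbounds}, \eqref{transfer0} and Rosenthal's inequality,
$$
\frac1N\E\frac{|\nabla\tilde h|^2}{1+\tilde h}\le\frac2NI(F)+C\Big\|\frac1N\sum_i|u(v^i)|^2\Big\|_p\le C+CN^{-1/4}\tau^{-1}.
$$
Since $\tilde h\le N^M$, H\"older's inequality gives $N\E[(1+\tilde h)\one_E\mathcal Y^2]\le C\|\mathcal Y\|_p^2$. By Cauchy-Schwarz and \eqref{transfer0}, we conclude that
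$$
\big|\E\big[\tilde h\,U[\div_gy]\big]\big|\le C\D_1^{1/2}\|\mathcal Y\|_p,\qquad\D_1:=\D+1+N^{-1/4}\tau^{-1}.
$$

\emph{Step 5: summation.} We have shown that, on $\I_l$,
$$
N|\Theta'|\le C\<l\>^{-2}\varrho^{-9/10}+CN^{-2\eta}\varrho^{-1}+C\D_1^{1/2}\|\mathcal Y\|_p.
$$
By Proposition \ref{renyi}, $\int_{\I_l}\D_1\le C$. On $\I_l\cap\{t\le T-N^{-4}\}$, the integral of $\varrho^{-1}$ is at most $C\log N$. By \eqref{Y} and \eqref{dual decay}, the integral of $N|\Theta'|$ over this set is at most $C\<l\>^{-2}+CN^{-2\eta}\log N$. The sum over $l<l_*$ is bounded, and so $|\Theta(T)|\le C/N$.
\end{proof}

\section{Convergence to the tensorised solution}\label{sec end}

We first pass from one particle to $m$ particles. A reduction of this type, based on an entropy inequality, is used in \cite[Section 6.4]{JiangWu}. Here we argue directly from \eqref{transfer}.

Let $\ell\le N/2$. Let $K(x,x')$ be a kernel on $\R^{3\ell}\times\R^{3\ell}$ which is canonical for $g^{\otimes\ell}$ and bounded by a fixed polynomial in $N$, $|x|$ and $|x'|$. Group the particles into $n=\lfloor N/\ell\rfloor$ disjoint blocks $x^1,\dots,x^n$ of size $\ell$. By symmetry, $(n-1)\int KF_{2\ell}$ is the mean under $F$ of $\frac1n\sum_{i\ne j}K(x^i,x^j)$. So \eqref{transfer} and Lemma \ref{GLZ} give
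\begin{equation}\label{block}
\Big|\int KF_{2\ell}\Big|\le C\frac\ell N\Big(\|K\|_p+\frac1N\Big).
\end{equation}
The squared Hellinger distance is subadditive on products. Hence, by \eqref{hell},
\begin{equation}\label{block f}
\Big|\int Kf^{\otimes2\ell}\Big|=\Big|\int K\,(f^{\otimes\ell}-g^{\otimes\ell})^{\otimes2}\Big|\le C\|K\|_{L^\infty}\,\ell N^{-7/6}.
\end{equation}

\begin{proof}[Proof of \eqref{main L1}]
The left-hand side is nondecreasing in $m$ and at most $2$. So we may assume that $m$ is a power of two. Let $\phi$ be a symmetric function on $\R^{3m}$ with $|\phi|\le1$. Let $\phi_\ell$ be the conditional expectation of $\phi-\E\phi$ given $v^1,\dots,v^\ell$. The projections on disjoint blocks are orthogonal, so $\|\phi_\ell\|_2^2\le\ell/m$ when $\ell$ divides $m$.

For $\ell=1,2,4,\dots,m/2$, the kernel
$$
K_\ell(x,x')=\phi_{2\ell}(x,x')-\phi_\ell(x)-\phi_\ell(x')
$$
is canonical. It satisfies $|K_\ell|\le6$ and $\|K_\ell\|_p\le C(\ell/m)^{1/p}$. By symmetry and telescoping,
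$$
\int\phi\,(F_m-f^{\otimes m})=m\int\phi_1(F_1-f)+\sum_\ell\frac m{2\ell}\int K_\ell\,(F_{2\ell}-f^{\otimes2\ell}).
$$
Proposition \ref{first}, \eqref{block} and \eqref{block f} bound the right-hand side by
$$
C\frac mN\Big(1+\sum_\ell\big((\ell/m)^{1/p}+N^{-1/6}\big)\Big)\le C\frac mN.
$$
This proves \eqref{main L1}.
\end{proof}

For the entropy bound we have to undo the time shift. At short times this requires an estimate on rare sets.

\begin{lemma}\label{rare}
Fix $n\ge0$. If $E\subset\R^3$ satisfies $g(E)\le CN^{-16/15}$, then
$$
\iint\one_E(v)P^n(1+|z|^{-1})F_2\le CN^{-1-c}.
$$
\end{lemma}

\begin{proof}
By \eqref{near}, it suffices to treat $K=\one_E(v)P^n(1+|z|^{-1}\one_{|z|>\delta'})$. By \eqref{hardy} and H\"older's inequality, $\|K\|_1+\|K\|_2^2\le C\int_E\<v\>^{2n}g\le CN^{-21/20}$. Let $K_1$ and $K_2$ be the two partial averages of $K$. They are nonnegative, bounded by $C\<\cdot\>^n$, and have mean $\|K\|_1$. Hence $\E K_j^r\le CN^{-31/30}$ for $1\le r\le p$. Now
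$$
0\le U[K]\le U[K^\circ]+\sum_i(K_1+K_2)(v^i).
$$
So \eqref{far} and Rosenthal's inequality give $\|U[K]\|_p\le CN^{-c}$, and we conclude by \eqref{transfer}.
\end{proof}

\begin{proof}[Proof of \eqref{main H}]
With $\xi=\log(g/f)$, we have $H_N=\int F\log h+N\int\xi F_1$.

By \eqref{Fbounds}, $F(\{\log F>x\})\le C^Ne^{-x}$. Together with $|\log g|\le CN^2\<v\>^8$, this gives $\|\log_+h\|_{L^2(F)}\le CN^3$. Proposition \ref{renyi} with $M=6/\theta$ then yields
$$
\int F\log h\le\frac1\theta\int F\tilde h^\theta+CN^3F(\{h>N^M\})^{1/2}\le C.
$$
Let $\xi_1=\max(-1,\min(\xi,1))$. As $\xi_1\le e^\xi-1$, we have $\int\xi_1f\le0$. So $\int\xi_1F_1\le C/N$ by Proposition \ref{first}. It remains to show that
\begin{equation}\label{last}
\int(\xi-1)_+F_1\le C/N.
\end{equation}
Let $c_1>0$ be a small constant.

\emph{Case $t\ge c_1N^{-8/5}$.} By \eqref{landau} and Proposition \ref{pointwise}, $|\p_t\log f|\le CN^{8/5}(\<v\>+\log N+|\log f|)^C$ on $[t,t+t_N]$. Since $t_NN^{8/5}=N^{-3/20}$, a continuity argument starting from $t+t_N$ shows that $|\xi|\le1$ wherever $\omega\le cN^c$. So $g(\{\xi>1\})\le C_nN^{-n}$ for all $n$. As $|\xi|\le CN^2\<v\>^8$, estimate \eqref{last} follows from \eqref{transfer}.

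\emph{Case $0<t<c_1N^{-8/5}$.} Let $E=\{f(t/2)<t^4\}$. If $c_1$ is small, $E^c$ meets the ball $\{|v|\le3\}$. Let $d$ be the regularised distance to $E^c$ \cite[Chapter VI, Theorem 2]{stein}. It is comparable to the distance, and satisfies $|\nabla d|+d|\nabla^2d|\le C$ on $E$. By \eqref{harnack} and \eqref{upper},
$$
\xi\le\Xi+\psi/t,\qquad\Xi=C\<v\>^6|\log t|,\qquad\psi=C\<v\>^6d^2.
$$
The function $\psi$ lies in $W^{2,\infty}_{loc}$, and $|L_{12}(\psi+\psi_*)|\le CP^C|z|^{-1}(\one_E(v)+\one_E(w))$ almost everywhere. By approximation, it is an admissible test function.

We have $\int_E\<v\>^8f(t/2)\le t^2\int\<v\>^8\sqrt{f(t/2)}\le Ct^2$. By Lemma \ref{shift}, both $f$ and $g$ then give $E$ a mass at most $CN^{-16/15}$ at all times in $[0,t]$. We use the weak form of \eqref{landau} on $[0,t/2]$, and that of \eqref{liouville} on $[0,t]$ with Lemma \ref{rare}. This gives
$$
\int\psi f^0\le Ct^2+\frac{Ct}N,\qquad\int\psi F_1(t)\le\int\psi f^0+\frac{Ct}N\le\frac{Ct}N.
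$$
So in \eqref{last} we may replace $(\xi-1)_+$ by $\xi_2=\min((\xi-1)_+,\Xi)$.

By \eqref{hell}, $g(\{\xi>1\})\le CN^{-7/6}$. If $t\ge N^{-9}$, Lemma \ref{rare} gives $\int\xi_2F_1\le CN^{-1-c}\log N$. If $t<N^{-9}$, Proposition \ref{first} gives
$$
\int\xi_2F_1\le\int(\xi-1)_+f+\int\Xi\,|F_1-f|\le g(\{\xi>1\})+Ct^{1/8}|\log t|\le\frac CN.
$$
This proves \eqref{last} and completes the proof of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{optimal}]
Subtracting a constant from $\iota$ does not change $\Delta:=\int\iota^2(f^0-f(t))\ne0$. So we may assume that $\int\iota f^0=0$. The law of $\sum_i\iota(v^i)$ is conserved, and therefore
$$
(N-1)\iint\iota\,\iota_*F_2=\int\iota^2(f^0-F_1)\longrightarrow\Delta\quad\text{as }N\to\infty.
$$
Let $\ell=\lfloor m/2\rfloor$ and $Z=\ell^{-1/2}\sum_{i\le\ell}\iota(v^i)$. Then $\E Z=0$, $\|Z\|_{2p}\le C$, and
$$
\int Z\otimes Z\,F_{2\ell}=\frac\ell N\,(\Delta+o(1)).
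$$
Let $Z_R$ be obtained by truncating $Z$ to $[-R,R]$ and recentring it under $g^{\otimes\ell}$. The kernel $Z\otimes Z-Z_R\otimes Z_R$ is canonical, and its $L^p$ norm is at most $C/R$. Fix $R$ large in terms of $\Delta$. By \eqref{block} and \eqref{block f}, for all large $N$,
$$
\Big|\int Z_R\otimes Z_R\,(F_{2\ell}-f^{\otimes2\ell})\Big|\ge\frac{|\Delta|}2\,\frac\ell N.
$$
Since $|Z_R|\le2R$, the lower bound in $L^1$ follows. The lower bound on $H_N$ is the case $m=N$ combined with Pinsker's inequality. Finally, the covariance matrix of $f(t)$ tends to the identity by \eqref{basic}, which gives the last assertion with $\iota$ linear.
\end{proof}

\end{document}
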